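\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\EE}{\mathfrak{E}}
\newcommand{\scp}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Theta functions and continued fractions]{Generalized theta functions and continued fractions: base points and embeddings}
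\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $k$th power of the theta line bundle on the moduli space of stable bundles of coprime rank $r$ and degree $d$ on a curve is base point free for $k\ge 11S$ and very ample for $k\ge 24S$, where $S$ is the sum of the partial quotients of the fraction $d/r$. For almost all degrees, this lowers the bounds of Popa--Roth and Esteves--Popa, which are of order $r$ and $r^2$, to $O(\log r\log\log r)$. The proof rests on a Clifford-type inequality, obtained by running Euclid's algorithm on a pair of vector bundles. We also treat the non-coprime case, and compute the space of maps from a general bundle of large rank to an arbitrary one.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Generalized theta functions}\label{sub:intro}
The Verlinde formula gives the number of linearly independent theta functions on a moduli space of vector bundles on a curve (see \cite{SzT} for a proof by wall-crossing in all ranks). It does not say whether these functions have a common zero, nor whether they can serve as projective coordinates. These two questions are the subject of this paper.

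Let $C$ be a smooth complex projective curve of genus $g\ge2$, and let $U(r,d)$ be the moduli space of semistable bundles of rank $r\ge2$ and degree $d$ on $C$. This space carries an ample theta line bundle $\Theta$ (cf.\ \S\ref{sub:theta}), whose restriction to the subvariety $SU(r,d)$ of bundles with a fixed determinant generates the Picard group.

The bounds of Le Potier, Popa and others on the level $k$ at which $\Theta^k$ becomes base point free, or very ample, grow like a power of the rank. We show that there is a bound of a different nature, which comes from the arithmetic of the slope.

\medskip
\noindent\textbf{Notation:} We expand a rational number in a continued fraction,
\[
\mu=a_0+\cfrac{1}{a_1+\cfrac{1}{\ddots+\cfrac1{a_s}}}\,,\qquad a_s\ge2\ \text{ if }s\ge1,
\]
and put $S(\mu)=a_1+\dots+a_s$. We write $\hom(X,Y)$ for $\dim\Hom(X,Y)$.

\begin{theorem}\label{thm:coprime}
Let $r$ and $d$ be coprime, and let $S=S(d/r)$. On $U(r,d)$, and hence on $SU(r,d)$, the line bundle $\Theta^k$ is
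\begin{itemize}
\item base point free for $k\ge 11S$, and
\item very ample for $k\ge 24S$.
\end{itemize}
\end{theorem}

The bounds hold for every curve, and they do not depend on the genus. The version for arbitrary $r$ and $d$ is Theorem \ref{thm:main}. As a rule, $S$ is exponentially smaller than $r$.

\begin{corollary}\label{cor:most}
Consider the residue classes $d$ modulo $r$ which are prime to $r$.
\begin{enumerate}
\item The proportion of classes for which $\Theta^k$ is very ample for all $k\ge 30\log r\log\log r$ tends to $1$ as $r\to\infty$.
\item Fix $\varepsilon\in(0,1)$. With the exception of $O(r^{1-\varepsilon}\log^2r)$ classes, $\Theta^k$ is very ample for all $k\ge r^\varepsilon$.
\end{enumerate}
\end{corollary}

\begin{example}
Let $d=514229$ and $r=832040$ be the 29th and 30th Fibonacci numbers. Then $S=29$, so there are no base points from level $319$ on, and we have an embedding from level $696$ on. The bounds of \cite{PR} and \cite{EP} are about $2\cdot10^5$ and $7\cdot10^{11}$.
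\end{example}

\begin{remark}
We do not decide whether $\Theta$ itself is base point free on $SU(r,d)$ in the coprime case. Our bound is also poor for the few slopes with a very large partial quotient: for $d=1$, we have $S=r$. Example \ref{ex:sharp} shows where the method loses in this case.
\end{remark}

In \S\ref{sub:count} and \S\ref{sub:euclid}, we outline the proof of base point freeness for coprime $r$ and $d$.

\subsection{The dimension count}\label{sub:count}
Put $\mu=d/r$. A bundle $F$ of rank $kr$ and slope $\mu+1-g$, with the right determinant, gives a section of $\Theta^k$. This section vanishes at a stable bundle $E$ exactly when $\Hom(F,E)\ne0$. We thus need to show that the bundles $F$ which map to $E$ do not fill up their moduli stack.

We sort the maps $F\to E$ by their images. Surjections exist only in positive codimension. For a proper subsheaf $I\subset E$, put
\[
\sigma=d\rk I-r\deg I>0.
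\]
The existence of a surjection $F\to I$ imposes at least $k\sigma+1$ conditions on $F$, while $I$ moves in a family of dimension at most $\hom(I,E/I)$. It is therefore enough to prove that
\begin{equation}\label{eq:goal}
\hom(I,E/I)\le k\sigma .
\end{equation}
Now $\sigma$ is the degree of the sheaf $I^*\otimes(E/I)$, and it can be as small as $1$, while the rank of this sheaf can be close to $r^2/4$. Estimates in the style of Clifford's theorem contain the rank as an additive term, and it is this term that we have to remove.

\subsection{Euclid's algorithm}\label{sub:euclid}
The Harder--Narasimhan slopes of $X=I$ are below $\mu$, and those of $Y=E/I$ are above $\mu$. We apply two operations to pairs with this property.
\begin{enumerate}
\item[A.] We break $X$ or $Y$ into smaller pieces, each staying on its side of $\mu$. When this is no longer possible, every nonzero map $X\to Y$ is injective or surjective.
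\item[B.] Given an injection $X\to Y$, we replace $Y$ by $Y/X$. Given a surjection, we replace $X$ by the kernel.
\end{enumerate}
Operation A divides $\sigma$ among the new pairs, and does not lower the total dimension of the spaces of maps. Operation B preserves $\sigma$, and lowers $\hom(X,Y)$ by at most $1$. At the end, either there are no maps, or $Y$ is a torsion sheaf, in which case $\hom(X,Y)=\sigma$.

What remains is to count the steps of type B. A sheaf of rank $n<r$ can be subtracted at most $\sigma/(n\|n\mu\|)$ times in a row, where $\|\cdot\|$ stands for the distance to the nearest integer. This number is large compared with $\sigma$ only if $n$ is the denominator of a good rational approximation of $\mu$. Summing over the runs of the algorithm, we arrive at \eqref{eq:goal} with $k=11S$.

\subsection{Contents of the paper}
In \S\ref{sec:theta} we recall the construction of theta functions, and introduce the two classes of sheaves on which the algorithm operates. The Clifford-type inequality, Theorem \ref{thm:clifford}, is proved in \S\ref{sec:euclid}. In \S\ref{sec:count} we carry out the dimension count, and we determine $\hom(F,E)$ for general $F$ and arbitrary $E$ (Theorem \ref{thm:natural}). To separate points and tangent vectors, we apply the same count to semistable bundles of rank $2r$; this is done in \S\ref{sec:main}, where we state and prove the main theorem. Corollary \ref{cor:most} is deduced in \S\ref{sec:arith}.

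\subsection{Historical remarks}
The theta line bundles were constructed by Drezet and Narasimhan \cite{DN}. The examples of Raynaud \cite{R} show that in integral slope the ample generator can have base points, while Faltings \cite{F} proved that every semistable $E$ is orthogonal to some bundle $F$. An account of the questions raised by these results may be found in \cite{B}.

The first effective bound is due to Le Potier \cite{LP}. Popa \cite{P} removed its dependence on the genus, and Popa and Roth \cite{PR} obtained base point freeness on $SU(r,d)$ from a level of about $hr/4$, where $h=\gcd(r,d)$. Esteves and Popa \cite{EP} showed that the level $r^2+r$ suffices to separate points, as well as tangent vectors at the smooth points. Much more is known for $d=1$: Brivio and Verra proved that the generator is very ample on $SU(2,1)$ \cite{BV1}, and that it defines a birational morphism on $SU(r,1)$ \cite{BV2}.

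The idea of sorting the maps $F\to E$ by their images, and of reducing the problem to the dimension of Quot schemes, is that of \cite{LP,P,PR}. Our contribution is the estimate used for this dimension. Descent along Euclid's algorithm appears in the work of Atiyah on elliptic curves \cite{A}, and in the work of King and Schofield \cite{KS} on general bundles in higher genus. In our situation the bundles are arbitrary, so they may decompose at any step; operation A takes care of this.

In summary, the paper contains:
\begin{itemize}
\item bounds for base point freeness and very ampleness which are almost logarithmic in the rank for almost all degrees;
\item an estimate for the dimension of Quot schemes which is proportional to $\sigma$, with no additive term;
\item an effective form of Faltings' theorem, valid for unstable bundles as well.
\end{itemize}

\section{Theta functions and slopes}\label{sec:theta}

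\subsection{Definitions}\label{sub:def}
Fix a rational number $\mu=d_0/r_0$ in lowest terms, with $r_0\ge1$. All sheaves below are coherent sheaves on $C$.
\begin{itemize}
\item The \textit{defect} of a sheaf $X$ is
\[
\delta(X)=\mu\rk X-\deg X\in\tfrac1{r_0}\Z .
\]
It is additive in exact sequences, and $|\delta(X)|\ge\|\mu\rk X\|$.
\item We denote by $\FF$ the class of sheaves all of whose subsheaves have $\delta\ge0$. These are the vector bundles whose Harder--Narasimhan slopes are at most $\mu$. A subsheaf of a member of $\FF$ is in $\FF$.
\item We denote by $\TT$ the class of sheaves all of whose nonzero quotients have $\delta<0$. It contains the torsion sheaves. A quotient of a member of $\TT$ is in $\TT$.
\item The Harder--Narasimhan filtration provides every sheaf $B$ with a subsheaf $B_+\in\TT$ such that $B/B_+\in\FF$.
\item For two sheaves $X$ and $Y$, we put
\[
\scp XY=\rk X\deg Y-\rk Y\deg X=\rk Y\cdot\delta(X)-\rk X\cdot\delta(Y).
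\]
This pairing is additive in both arguments, and $\scp XX=0$.
\end{itemize}
Note that
\begin{equation}\label{eq:positive}
\scp XY=\rk Y\cdot|\delta(X)|+\rk X\cdot|\delta(Y)|\ge0\qquad\text{for }X\in\FF,\ Y\in\TT .
\end{equation}

\subsection{The theta line bundle}\label{sub:theta}
For a positive integer $f$ and a line bundle $\Lambda$ on $C$, let $\BB(f,\Lambda)$ be the fiber over $[\Lambda]$ of the determinant map from the stack of rank-$f$ bundles to the Picard variety. It is a smooth irreducible stack, of dimension
\begin{equation}\label{eq:dimB}
f^2(g-1)-g=-\chi(F,F)-g,\qquad F\in\BB(f,\Lambda),
\end{equation}
where $\chi(X,Y)=\hom(X,Y)-\dim\Ext^1(X,Y)$.

We say that $(f,\Lambda)$ is \textit{complementary} to $\mu$ if $\deg\Lambda=f(\mu+1-g)$. In this case, the Riemann--Roch theorem gives
\begin{equation}\label{eq:RR}
\chi(F,X)=-f\,\delta(X)\qquad\text{for }F\in\BB(f,\Lambda)\text{ and any sheaf }X.
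\end{equation}

Let $r=hr_0$ and $d=hd_0$, and choose a line bundle $\Lambda_0$ such that $(r_0,\Lambda_0)$ is complementary to $\mu$. This choice determines the line bundle $\Theta$ on $U(r,d)$. We will use the following standard facts \cite{DN,LP}.
\begin{itemize}
\item Every bundle $F\in\BB(kr_0,\Lambda_0^k)$, stable or not, defines a section $\theta_F$ of $\Theta^k$, up to a scalar.
\item For a family $\mathcal E$ of semistable bundles of rank $r$ and degree $d$, the direct image $R\pi_*(F^*\otimes\mathcal E)$ along $C$ is represented, locally on the base, by a square matrix of functions. Up to a unit, the pull-back of $\theta_F$ to the base is the determinant of this matrix.
\end{itemize}
In particular, $\theta_F(E)=0$ if and only if $\Hom(F,E)\ne0$.

\section{Euclid's algorithm for pairs of sheaves}\label{sec:euclid}

\noindent\textbf{Notation:} For an integer $h\ge1$, we put
\begin{equation}\label{eq:kappa}
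\kappa_h=1+10.1\,S(\mu)+2.5\,(h-1).
\end{equation}

The goal of this section is the following inequality.

\begin{theorem}\label{thm:clifford}
If $X\in\FF$, $Y\in\TT$ and $\rk X+\rk Y\le hr_0$, then
\[
\hom(X,Y)\le\kappa_h\scp XY .
\]
\end{theorem}

\subsection{Minimal sheaves}

\begin{definition}
A nonzero sheaf $X\in\FF$ is \textit{minimal} if its only quotients in $\FF$ are $0$ and $X$. A nonzero sheaf $Y\in\TT$ is \textit{minimal} if its only subsheaves in $\TT$ are $0$ and $Y$.
\end{definition}

\begin{lemma}\label{lem:minimal}
\begin{enumerate}
\item Every member of $\FF$ has a finite filtration whose graded pieces are minimal members of $\FF$. The same holds for $\TT$.
\item The endomorphisms of a minimal sheaf are the scalars.
\item If $X\in\FF$ and $Y\in\TT$ are minimal, then every nonzero map $X\to Y$ is injective or surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A nonzero member of either class which is not minimal is an extension of two nonzero members of the same class. For $\FF$, we conclude by induction on the rank. For $\TT$, we use induction on the positive integer $-r_0\delta$.

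(2) The image of an endomorphism is both a subsheaf and a quotient, so it lies in the same class as the sheaf. By minimality, a nonzero endomorphism is injective in the case of $\FF$, and surjective in the case of $\TT$. In both cases it is invertible. The endomorphisms thus form a finite-dimensional division algebra over $\C$, which must be $\C$.

(3) Let $B$ be the image of the map. The sheaf $B/B_+$ is a quotient of $X$, and it lies in $\FF$. If it is nonzero, then $X\to B/B_+$ is an isomorphism, and the map is injective. If it is zero, then $B$ is a nonzero subsheaf of $Y$ lying in $\TT$, and so $B=Y$.
\end{proof}

The next statement is the analogue of division with remainder.

\begin{lemma}\label{lem:division}
Let $X\in\FF$ and $Y\in\TT$.
\begin{enumerate}
\item If $X$ is minimal, then $Y$ has a finite filtration in which every graded piece is either a copy of $X$, or a minimal sheaf $Y_i\in\TT$ such that
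\[
\Hom(X,Y_i)=0\quad\text{or}\quad\rk Y_i<\rk X .
\]
\item If $Y$ is minimal and of positive rank, then $X$ has a finite filtration in which every graded piece is either a copy of $Y$, or a minimal sheaf $X_i\in\FF$ such that
\[
\Hom(X_i,Y)=0\quad\text{or}\quad\rk X_i\le\rk Y .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use induction on $\rk Y$. By Lemma \ref{lem:minimal}(1), we may assume that $Y$ is minimal. The trivial filtration will do, unless $\rk Y\ge\rk X$ and there is a nonzero map $X\to Y$. Such a map is injective: if it is surjective, then its kernel is a torsion-free sheaf of rank $0$, and if it is not, then Lemma \ref{lem:minimal}(3) applies. The cokernel lies in $\TT$ and has smaller rank than $Y$, and we apply the inductive hypothesis to it.

(2) We use induction on $\rk X$. We may again assume that $X$ is minimal, that $\rk X>\rk Y$, and that there is a nonzero map $X\to Y$. This map cannot be injective, so it is surjective. Its kernel lies in $\FF$ and has smaller rank than $X$.
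\end{proof}

\subsection{The recursion}
Fix $h\ge1$, and define the \textit{weight} of a positive integer $n$ as
\[
w(n)=\begin{cases}\dfrac1{n\|n\mu\|}&\text{if }n<r_0,\\[3mm]
\dfrac{(h-1)r_0^2}{n^2}&\text{if }n\ge r_0.\end{cases}
\]
For integers $n_0\ge n_1\ge0$, we define $W(n_0,n_1)$ by $W(n_0,0)=0$ and, for $n_1\ge1$,
\begin{equation}\label{eq:W}
W(n_0,n_1)=w(n_1)+\max\big\{W(n_1,n_2)\,\big|\;0\le n_2\le\min(n_1,\,n_0-n_1)\big\}.
\end{equation}
This is a valid recursion, since $n_1+n_2<n_0+n_1$.

\begin{proposition}\label{prop:recursion}
Let $X\in\FF$ and $Y\in\TT$ be minimal, and denote by $n_0\ge n_1$ their ranks, in decreasing order. If $n_0+n_1\le hr_0$, then
\[
\hom(X,Y)\le\big(1+W(n_0,n_1)\big)\scp XY .
\]
\end{proposition}

\begin{proof}
We use induction on $n_0+n_1$. If $n_1=0$, then $Y$ is a torsion sheaf, and
\[
\hom(X,Y)=\rk X\deg Y=\scp XY.
\]
We may thus assume that $n_1\ge1$, and also that $\Hom(X,Y)\ne0$.

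We first claim that
\begin{equation}\label{eq:run}
\frac{n_0}{n_1}\le w(n_1)\scp XY .
\end{equation}
Indeed, one of the two terms in \eqref{eq:positive} is at least $n_0\|n_1\mu\|$, and this gives \eqref{eq:run} for $n_1<r_0$. If $n_1\ge r_0$, then $n_0\le(h-1)r_0$. As $|\delta(Y)|\ge1/r_0$, we also have $\scp XY\ge n_1/r_0$, and \eqref{eq:run} follows again.

Now there are two cases.
\begin{itemize}
\item Suppose that $\rk X\le\rk Y$. Take the filtration of $Y$ from Lemma \ref{lem:division}(1), and let $m$ be the number of copies of $X$ in it. We have $m\ge1$: otherwise the filtration would be trivial by the minimality of $Y$, while $Y$ satisfies neither of the two conditions imposed on the $Y_i$. Counting ranks, we see that
\[
m\le n_0/n_1\qquad\text{and}\qquad\rk Y_i\le n_0-n_1.
\]
Left exactness of $\Hom$, Lemma \ref{lem:minimal}(2), and the equality $\scp XX=0$ give
\[
\hom(X,Y)\le m+\sum_i\hom(X,Y_i),\qquad \scp XY=\sum_i\scp X{Y_i}.
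\]
The terms of the last sum are nonnegative by \eqref{eq:positive}. If $\Hom(X,Y_i)\ne0$, then $n_2=\rk Y_i$ is one of the values allowed in \eqref{eq:W}. By the inductive hypothesis, we therefore have, for every $i$,
\[
\hom(X,Y_i)\le\big(1+W(n_0,n_1)-w(n_1)\big)\scp X{Y_i}.
\]
We sum over $i$, and bound $m$ by means of \eqref{eq:run}.

\item Suppose that $\rk X>\rk Y$. Take the filtration of $X$ from Lemma \ref{lem:division}(2), and let $m$ be the number of copies of $Y$ in it. The minimality of $X$ implies that $m\ge1$, so $m\le n_0/n_1$ and $\rk X_i\le n_0-n_1$. This time
\[
\hom(X,Y)\le m+\sum_i\hom(X_i,Y),\qquad \scp XY=\sum_i\scp{X_i}Y .
\]
If $\Hom(X_i,Y)\ne0$, then $n_2=\rk X_i$ is allowed in \eqref{eq:W}, and we finish as in the first case.\qedhere
\end{itemize}
\end{proof}

\subsection{Continued fractions}
Let $q_{-1}=0$, $q_0=1$ and $q_i=a_iq_{i-1}+q_{i-2}$ be the denominators of the convergents of $\mu$, so that $q_s=r_0$. By the best approximation property of the convergents \cite[Chapter II]{Kh}, for $1\le i\le s$ we have
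\begin{equation}\label{eq:best}
\|n\mu\|\ge\frac1{q_i+q_{i-1}}\ge\frac1{(a_i+2)\,q_{i-1}}\qquad\text{whenever }1\le n<q_i .
\end{equation}

\begin{lemma}\label{lem:W}
For all $n_0\ge n_1\ge0$, we have $1+W(n_0,n_1)\le\kappa_h$.
\end{lemma}

\begin{proof}
Unwinding \eqref{eq:W}, we can write $W(n_0,n_1)=w(n_1)+\dots+w(n_l)$, where
\[
n_1\ge\dots\ge n_l\ge1\qquad\text{and}\qquad n_j\ge n_{j+1}+n_{j+2}\ \text{ for }j\le l-2.
\]
Let $\varphi_1,\varphi_2,\ldots=1,1,2,3,5,\dots$ be the Fibonacci numbers. If we list the terms of our sequence which are at least $q$ in increasing order, then the $t$th of them is at least $q\varphi_t$. Hence
\begin{equation}\label{eq:fib}
\sum_{n_j\ge q}\frac q{n_j}\le\sum_t\frac1{\varphi_t}<3.36,\qquad
\sum_{n_j\ge q}\frac{q^2}{n_j^2}\le\sum_t\frac1{\varphi_t^2}<2.5 .
\end{equation}
If $q_{i-1}\le n_j<q_i$, then $w(n_j)\le(a_i+2)\,q_{i-1}/n_j$ by \eqref{eq:best}. The total weight of these terms is thus at most $3.36\,(a_i+2)\le10.1\,a_i$. By the second inequality in \eqref{eq:fib}, the total weight of the terms with $n_j\ge r_0$ is at most $2.5\,(h-1)$. These ranges cover all positive integers, and the lemma follows.
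\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clifford}]
Choose filtrations of $X$ and $Y$ with minimal graded pieces $X_i$ and $Y_j$. By Proposition \ref{prop:recursion} and Lemma \ref{lem:W},
\[
\hom(X,Y)\le\sum_{i,j}\hom(X_i,Y_j)\le\kappa_h\sum_{i,j}\scp{X_i}{Y_j}=\kappa_h\scp XY.\qedhere
\]
\end{proof}

\subsection{Quot schemes}
Recall that the Zariski tangent space of the Quot scheme of $E$ at a subsheaf $I$ is $\Hom(I,E/I)$. If $E$ is stable of slope $\mu$ and $I\ne0$, then $I\in\FF$ and $E/I\in\TT$. We obtain the following estimate.

\begin{corollary}\label{cor:quot}
Let $E$ be a stable bundle of rank $r=hr_0$ and degree $d=hd_0$. The Quot scheme of subsheaves of $E$ of rank $n\ge1$ and degree $e$, if it is not empty, has dimension at most $\kappa_h(nd-re)$.
\end{corollary}

\begin{example}\label{ex:sharp}
The dependence on the partial quotients cannot be removed from this estimate. Let $2\le r\le g+1$, and let $L$ be a line bundle of degree $1$. As $h^1(L^{-1})=g$, there is an extension
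\[
0\to\OO^{r-1}\to E\to L\to0
\]
given by linearly independent classes, and then $\Hom(E,\OO)=0$. A stable bundle of slope at most $0$ other than $\OO$ receives no nonzero map from $\OO$ or from $L$. Hence all nonzero quotients of $E$ have positive degree, and so $E$ is stable of slope $1/r$.

The subsheaves $\OO\subset E$ have $nd-re=1$, and they form a family of dimension at least $r-2$, while $S(1/r)=r$. These subsheaves are all isomorphic, so they impose the same condition on $F$. The count of the next section does not notice this.
\end{example}

\section{Maps from a general bundle}\label{sec:count}

In this section, $(f,\Lambda)$ is complementary to $\mu$, and $\BB=\BB(f,\Lambda)$.

\medskip
\noindent\textbf{Convention:} We say that a set of points of $\BB$ has \textit{codimension at least $c$} if it is contained in a countable union of locally closed substacks of codimension at least $c$. Since the ground field is uncountable, such a set cannot contain a nonempty closed substack of codimension less than $c$, as one sees on a smooth atlas.

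\subsection{The codimension estimate}

\begin{definition}
Let $E\in\FF$ be nonzero. A map $F\to E$ is \textit{essential} if its cokernel lies in $\TT$.
\end{definition}

We will meet essential maps in two situations.

\begin{lemma}\label{lem:essential}
\begin{enumerate}
\item If $E\in\FF$ is minimal, then every nonzero map $F\to E$ is essential.
\item If $E$ is semistable of slope $\mu$, then a map $F\to E$ is essential, unless its image lies in a subsheaf $E'\ne E$ with $\delta(E')=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be the cokernel. In case (1), $Q/Q_+\in\FF$ is a quotient of $E$ by a nonzero subsheaf, and thus it vanishes. In case (2), all quotients of $E$ have $\delta\le0$. So if $Q\notin\TT$, then $Q$ has a nonzero quotient $Q'$ with $\delta(Q')=0$, and we take for $E'$ the kernel of $E\to Q'$.
\end{proof}

\begin{proposition}\label{prop:count}
Let $E\in\FF$ have rank $n$, where $1\le n\le hr_0$ and $n<f$.
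\begin{enumerate}
\item The set of $F\in\BB$ which admit a surjection onto $E$ has codimension at least $\dim\End(E)$.
\item The set of $F\in\BB$ which admit an essential, non-surjective map to $E$ has codimension at least $1$ if $f\ge\kappa_hn$, and at least $2$ if $f>\kappa_hn$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a bundle $I$ of rank less than $f$, and let $\EE_I$ be the stack of pairs consisting of a bundle $F\in\BB$ and a surjection $F\to I$. Taking the kernel $B$ of the surjection, we obtain a map
\[
\EE_I\to\BB(f-\rk I,\ \Lambda\otimes\det I^{-1}),
\]
whose fiber over $B$ is the stack $[\Ext^1(I,B)/\Hom(I,B)]$, of dimension $-\chi(I,B)$. Using \eqref{eq:dimB} and \eqref{eq:RR}, we find that
\begin{equation}\label{eq:dimE}
\dim\EE_I=-\chi(B,B)-g-\chi(I,B)=-\chi(F,B)-g=\dim\BB-f\,\delta(I).
\end{equation}

(1) Take $I=E$. As $\delta(E)\ge0$, we have $\dim\EE_E\le\dim\BB$. The group $\Aut(E)$ acts freely on the set of surjections $F\to E$. The nonempty fibers of $\EE_E\to\BB$ thus have dimension at least $\dim\End(E)$, and the statement follows.

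(2) Let $I\subset E$ be the image of such a map, and put $Q=E/I$. Then $I\in\FF$, and $Q$ is a nonzero member of $\TT$, so $\delta(I)=\delta(E)-\delta(Q)>0$. There are countably many choices for the rank and the degree of $I$; we fix one of them.

Let $Z$ be the open subscheme of the corresponding Quot scheme where $Q\in\TT$. At every point of $Z$, we have
\[
\scp IQ=\scp IE=n\,\delta(I)-\rk I\cdot\delta(E)\le n\,\delta(I).
\]
Applying Theorem \ref{thm:clifford} to the tangent spaces $\Hom(I,Q)$, we obtain
\[
\dim Z\le\kappa_h\,n\,\delta(I).
\]
Consider the stack of triples formed by a point $I\in Z$, a bundle $F\in\BB$ and a surjection $F\to I$. By \eqref{eq:dimE}, its dimension is at most $\dim\BB-(f-\kappa_hn)\,\delta(I)$. The surjection may be rescaled, so the nonempty fibers of this stack over $\BB$ have positive dimension. Its image in $\BB$ therefore has codimension at least
\[
1+(f-\kappa_hn)\,\delta(I).
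\]
Since $\delta(I)>0$, and codimensions are integers, both claims follow.
\end{proof}

\subsection{The generic value of $\hom(F,E)$}
For every subsheaf $E'\subset E$, we have $\hom(F,E)\ge\chi(F,E')$. The next theorem says that for a general bundle $F$ of large enough rank, the best of these lower bounds is attained. No genericity is required of $E$.

\begin{theorem}\label{thm:natural}
Let $E$ be any vector bundle of rank $n\le hr_0$, and assume that $f>n$ and $f\ge\kappa_hn$. Then for $F$ in a dense open substack of $\BB$, we have
\[
\hom(F,E)=\max_{E'\subset E}\chi(F,E').
\]
In particular, $\Hom(F,E)=0$ if $E\in\FF$.
\end{theorem}

\begin{proof}
Assume first that $E\in\FF$. If $E$ is minimal, then Lemma \ref{lem:essential}(1) and Proposition \ref{prop:count} show that $\Hom(F,E)=0$ for some $F\in\BB$. By semicontinuity and the irreducibility of $\BB$, this holds on a dense open substack. For an arbitrary $E\in\FF$, we apply this to the graded pieces provided by Lemma \ref{lem:minimal}(1).

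Next, assume that $E$ is a bundle in $\TT$. By Serre duality,
\[
\Ext^1(F,E)^*\simeq\Hom(F^*\otimes K_C^{-1},E^*).
\]
The slopes of $E^*$ are less than $-\mu$, and $F^*\otimes K_C^{-1}$ has slope $-\mu+1-g$. Moreover, $S(-\mu)=S(\mu)$, in view of the identity of continued fractions
\[
1-[0;a_1,a_2,\dots]=[0;1,a_1-1,a_2,\dots]\qquad(a_1\ge2).
\]
The first step, applied to the slope $-\mu$, then shows that $\Ext^1(F,E)=0$ for general $F$.

Finally, let $E$ be arbitrary. For general $F$, we have $\Hom(F,E/E_+)=0$ and $\Ext^1(F,E_+)=0$, and therefore $\hom(F,E)=\hom(F,E_+)=\chi(F,E_+)$.
\end{proof}

\section{The main theorem}\label{sec:main}

\subsection{The statement}
Recall the constants $\kappa_h$ defined in \eqref{eq:kappa}.

\begin{theorem}\label{thm:main}
Let $r\ge2$ and $d$ be integers, and put $\mu=d/r$ and $h=\gcd(r,d)$. Consider the linear system on $U(r,d)$ spanned by the sections $\theta_F$ of $\Theta^k$.
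\begin{enumerate}
\item[I.] If $k\ge h\,\kappa_h$, then this system has no base points.
\item[II.] If $k>2h\,\kappa_{2h}$, then it also separates points and tangent vectors on the open set of stable bundles.
\end{enumerate}
\end{theorem}

In the proof, we write $r=hr_0$, $f=kr_0$ and $\BB=\BB(f,\Lambda_0^k)$.

\subsection{Proof of part I}
The hypothesis says that $f\ge\kappa_hr$. As $r\ge2$, we have $S(\mu)>0$ or $h>1$, and so $\kappa_h>1$ and $f>r$. A semistable bundle $E$ of slope $\mu$ lies in $\FF$. By Theorem \ref{thm:natural}, there is an $F\in\BB$ with $\Hom(F,E)=0$, and this means that $\theta_F(E)\ne0$.\qed

\subsection{Proof of part II}
Now the hypothesis says that $f>\kappa_{2h}\cdot2r$. We begin with an observation on bundles of twice the rank.

\begin{lemma}\label{lem:double}
Let $E$ and $E'$ be stable bundles of rank $r$ and degree $d$, and let $G$ be either $E\oplus E'$, or an extension of $E$ by itself. Then the set of $F\in\BB$ which admit an essential map to $G$ has codimension at least $2$.
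\end{lemma}

\begin{proof}
The bundle $G$ lies in $\FF$ and has rank $2hr_0$. It has an endomorphism which is not a scalar: a projection in the first case, and the composition $G\to E\to G$ in the second. The lemma thus follows from the two parts of Proposition \ref{prop:count}, with $2h$ in place of $h$.
\end{proof}

Fix a stable bundle $E\in U(r,d)$, and consider
\[
D_E=\{F\in\BB\,|\;\Hom(F,E)\ne0\}.
\]
Since $\chi(F,E)=0$, this set is locally the zero locus of a determinant. It is not all of $\BB$, by part I. It is not empty either, as it contains bundles of the form $E\oplus B$. Hence $D_E$ has codimension exactly $1$, and it is not covered by finitely many sets of the type described in Lemma \ref{lem:double}.

\medskip
\noindent\textit{Separation of points.} Let $E'\not\simeq E$ be another stable bundle. Choose $F\in D_E$ which admits no essential map to $E\oplus E'$, and let $\phi:F\to E$ be nonzero. The only proper subsheaves of $E\oplus E'$ with $\delta=0$ are $0$, $E$ and $E'$. If there were a nonzero map $\phi':F\to E'$, then $(\phi,\phi')$ would be essential by Lemma \ref{lem:essential}(2). We conclude that $\theta_F(E)=0$ and $\theta_F(E')\ne0$.

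\medskip
\noindent\textit{Separation of tangent vectors.} A nonzero tangent vector $v\in\Ext^1(E,E)$ at $E$ corresponds to a non-split extension
\[
0\to E\to G\to E\to0,
\]
which we also regard as a family of bundles over the ring $R=\C[\epsilon]/(\epsilon^2)$. Choose $F\in D_E$ which admits no essential map to $E\oplus E$, and none to $G$. We make two observations, both based on Lemma \ref{lem:essential}(2).
\begin{itemize}
\item The nonzero proper subsheaves of $E\oplus E=E\otimes\C^2$ with $\delta=0$ are the sheaves $E\otimes\ell$, where $\ell\subset\C^2$ is a line. Two linearly independent maps $F\to E$ would thus define an essential map to $E\oplus E$. Hence $\Hom(F,E)$ is spanned by a single element $\phi$.
\item As the extension does not split, the only nonzero proper subsheaf of $G$ with $\delta=0$ is the kernel of $G\to E$. A lift of $\phi$ to $G$ would thus be essential. Hence there is no such lift.
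\end{itemize}
By the first observation, $\Hom(F,E)$ and $\Ext^1(F,E)$ are both one-dimensional. Therefore $R\Gamma(C,F^*\otimes G)$ is represented by a complex of $R$-modules
\[
R\xrightarrow{\ c\epsilon\ }R,\qquad c\in\C.
\]
If $c$ were zero, then the map $\Hom(F,G)\to\Hom(F,E)$ would be the surjection $R\to R/\epsilon R$, contrary to the second observation. So $c\ne0$. According to \S\ref{sub:theta}, the pull-back of $\theta_F$ to $\operatorname{Spec}R$ is $c\epsilon$, up to a unit. The section $\theta_F$ thus vanishes at $E$, and its derivative along $v$ does not. This completes the proof of Theorem \ref{thm:main}.\qed

\subsection{The coprime case}

\begin{proof}[Proof of Theorem \ref{thm:coprime}]
Here $h=1$, and $S\ge2$ because $d/r$ is not an integer. Hence
\[
\kappa_1=1+10.1\,S\le11S\qquad\text{and}\qquad2\kappa_2=7+20.2\,S<24S .
\]
All points of the projective variety $U(r,d)$ are stable, so a morphism from it which separates points and tangent vectors is a closed embedding. Both statements now follow from Theorem \ref{thm:main}, and they pass to the closed subvariety $SU(r,d)$.
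\end{proof}

\section{The size of the sum of partial quotients}\label{sec:arith}

It remains to prove Corollary \ref{cor:most}. For part (1), we use the law of large numbers of Rukavishnikova \cite{Ru} (see \cite{ABH} for a sharp form): for every $\eta>0$, the proportion of the classes $d$ prime to $r$ which satisfy
\[
\Big|S(d/r)-\frac{12}{\pi^2}\log r\log\log r\Big|\le\eta\log r\log\log r
\]
tends to $1$ as $r\to\infty$. Since $24\cdot12/\pi^2<30$, part (1) follows from Theorem \ref{thm:coprime}.

Part (2) needs only a standard counting argument.

\begin{lemma}\label{lem:count}
Let $r\ge2$ and $M\ge1$. With at most $2r(1+\log r)/M$ exceptions, the classes $d$ prime to $r$ satisfy
\[
S(d/r)\le M\,(1+2\log_2r).
\]
\end{lemma}

\begin{proof}
Since $q_i\ge2q_{i-2}$, the continued fraction of $d/r$ has length $s\le1+2\log_2r$. It is thus enough to count the classes for which some $a_i$ with $i\ge1$ exceeds $M$. For such a class, the integer $q=q_{i-1}<r$ satisfies
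\[
0<\|qd/r\|\le\frac1{q_i}<\frac1{Mq}.
\]
Fix $q$, and put $e=\gcd(q,r)$. The inequality says that $qd$ is congruent modulo $r$ to a nonzero multiple of $e$ of absolute value less than $r/(Mq)$. There are at most $2r/(Mqe)$ such multiples, and each of them arises from at most $e$ classes $d$. Summing $2r/(Mq)$ over $q<r$, we obtain the lemma.
\end{proof}

We take $M=r^\varepsilon/(24(1+2\log_2r))$, which is at least $1$ for large $r$. Then $24S\le r^\varepsilon$ outside a set of $O(r^{1-\varepsilon}\log^2r)$ classes, and part (2) of Corollary \ref{cor:most} follows from Theorem \ref{thm:coprime}.

\end{document}
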